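# Hyperbolic sets and Lorenz attractors of generic dissipative flows in dimension three

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider $C^1$ vector fields of negative divergence on a three dimensional trapping region. We show that for an open and dense set of them the chain recurrent set consists of finitely many hyperbolic basic sets and finitely many Lorenz attractors. In particular there is no $C^1$ Newhouse phenomenon in this class. When no Lorenz attractor is present, the rotation cone is a locally constant rational polyhedral cone.

## 1. Introduction.

Passeggi [Pa] proved that the rotation set is a rational polygon for a $C^0$ open and dense set of torus homeomorphisms homotopic to the identity. His argument has two parts: an axiom A system has a finite combinatorial description, and such systems are $C^0$ dense [SS]. The first part has a counterpart for flows, where the rotation set becomes Fried's cone of homological directions [Fr]. So a differentiable version of this result, as of many others on typical dynamics, rests on a density theorem in the $C^1$ topology.

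For surface diffeomorphisms this is Smale's density conjecture. Major steps were taken in [PS], [Mo] and [MMP], and a proof has recently been announced in [An]. Flows in dimension three bring two more difficulties. They need not have a global cross section, and they have equilibria, so that the Lorenz attractor is a persistent obstruction to hyperbolicity [GW]. It is conjectured that sets of Lorenz type [MPP] are the only obstruction. The following is known for $C^1$ generic three dimensional flows:

- the conjectured picture holds if there are only finitely many sinks and sources (Morales and Pacifico [MP]);
- it holds away from homoclinic tangencies (Crovisier and Yang [CY1], after [ARH] and [GY]).

What remains is to rule out persistent tangencies. We do this for flows that contract volume, the class which contains the Lorenz equations.

Let $U$ be a compact Riemannian three-manifold with boundary. Denote by $\mathfrak X_-(U)$ the space of $C^1$ vector fields on $U$ that point inwards along $\partial U$ and have negative divergence, with the $C^1$ topology. A compact invariant set is *singular hyperbolic* if its equilibria are hyperbolic and it has a dominated splitting $E^s\oplus E^{cu}$, where the line $E^s$ is uniformly contracted and area in $E^{cu}$ is uniformly expanded. By a *Lorenz attractor* we mean a transitive singular hyperbolic attractor containing both equilibria and regular orbits.

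**Theorem.** *There is an open and dense set $\mathcal D\subset\mathfrak X_-(U)$ such that the chain recurrent set of every $X\in\mathcal D$ is a finite disjoint union of hyperbolic equilibria, hyperbolic basic sets and Lorenz attractors.*

This is restated below as Theorem 7.2. It is false in the $C^2$ topology, as one sees by suspending Newhouse's examples [Ne].

Every invariant probability has an asymptotic cycle in $H_1(U;\mathbb R)$. We call the cone spanned by these cycles the *rotation cone*.

**Corollary.** *Every $C^2$ field in $\mathcal D$ has finitely many physical measures, whose basins cover almost all of $U$. If $X\in\mathcal D$ has no Lorenz attractor, for instance if it has no equilibria, its rotation cone is spanned by finitely many closed orbits and is constant near $X$.*

The first assertion is the $C^1$ form of Palis' conjecture on finiteness of attractors, for this class.

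The idea is to leave the smooth category for a while. Away from the equilibria we replace all tangencies by corners, and obtain a Lipschitz flow which is uniformly hyperbolic in the way a Lozi map is (Section 3). We put the corners in general position (Section 4) and create enough attractors to catch a piece of every unstable curve (Section 5). Then we make all corners wandering, after which they can be smoothed (Section 6). The equilibria are treated in Section 7: if domination fails along a separatrix, the separatrix can be captured by another attractor.

Several ideas are borrowed. Enlarging gaps along a wandering piece of orbit is Moreira's [Mo]. Small oscillations at a tangency go back to Newhouse. Lemma 2.2 is a form of the avalanche principle [GS]. Section 4 uses the transversality method of [PoS], and Lemma 5.1 is a growth lemma as in the theory of hyperbolic maps with singularities [Yo]. Contradicting Lyapunov stability with a captured unstable manifold is an argument used by Potrie [Po]. The tangencies near a saddle-focus are those of [OS]. We do not use [An], and we make no claim that our treatment of the nonsingular part is different from the proofs announced there.

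## 2. Generic flows and broken flows.

### 2.1. Generic properties.

We regard $U$ as a trapping region in a closed manifold. The *linear Poincaré flow* is the derivative cocycle on the planes normal to the field at regular points. We call $X$ *generic* if it lies in a residual set on which the following known statements hold.

- **(R1)** Equilibria and periodic orbits are hyperbolic, and equilibria have simple eigenvalues.
- **(R2)** A chain transitive compact invariant set on which the linear Poincaré flow has a dominated splitting is hyperbolic if it contains no equilibrium. A non-trivial chain class with such a splitting is singular hyperbolic for $X$ or $-X$ ([ARH], [GY], [CY1]).
- **(R3)** If an equilibrium has a one dimensional unstable manifold and a non-trivial chain class, then this class is Lyapunov stable and each unstable separatrix is dense in it [GY].
- **(R4)** A Lyapunov stable singular hyperbolic chain class is a transitive attractor, and its continuation remains one for nearby fields ([MP], [CY2]).

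Fix compact trapping regions $U_0\subset U_1\subset U$, with $U_0$ possibly empty, such that the closure of $B=U_1\setminus U_0$ contains no equilibrium. Sections 3 to 6 prove the following.

**Theorem 2.1.** *A generic $X\in\mathfrak X_-(U)$ has arbitrarily $C^1$ small perturbations whose chain recurrent set in $B$ is hyperbolic.*

### 2.2. Broken flows.

Choose finitely many disjoint transverse discs in $B$, with coordinates and with disjoint flow boxes, and let $\Sigma$ be their union. Take unions of smaller open discs $\Sigma^0\Subset\Sigma^1\Subset\Sigma$. We can arrange that orbits near the maximal invariant set of $B$ meet $\Sigma^0$ at bounded time intervals.

A *jump* is a homeomorphism $h$ of $\Sigma$, supported in $\Sigma^1$, with $\operatorname{Lip}(h-\mathrm{id})$ small. If $X$ is smooth, we interpolate linearly from the identity to $h$ along the flow boxes and get a Lipschitz field $X_h$, which we call a *broken flow*. It is smooth when $h$ is. If $h$ is sufficiently $C^0$ close to the identity, then
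$$\operatorname{Lip}(X_h-X)\le C\operatorname{Lip}(h-\mathrm{id})+o(1),$$
where $C$ is uniform on a $C^1$ neighborhood of $X$.

We write $g$ for the return map: apply $h$, then follow $X$ to the next disc. Its discontinuities at $\partial\Sigma$ are artificial, because $h$ is the identity there. We always follow a small connected set along the discs, slightly enlarged, that are met by one of its points. With this convention we treat $g^n$ as the iterate of a surface homeomorphism. Counting or ignoring the crossings near $\partial\Sigma$ only changes constants.

A *smooth perturbation* inserts a $C^1$ small smooth jump just before or just after $h$. We record the crossing point at the moment when $h$ acts, so a jump $\psi$ inserted before $h$ replaces $g$ by $\psi\circ g$.

Suppose that $h$ is smooth on each closed cell of a decomposition by a finite union $S$ of segments. A *chain* along an orbit segment is a choice, at each step, of one of the one-sided derivatives of $g$. The choices at different times are independent. We write $A^n$ for the product of a chain of length $n$. Negative divergence gives $b>0$ such that, for all small jumps,
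$$|\det A^n|\le Ce^{-bn}.\tag{2.1}$$

A *hyperbolic broken flow* comes with a compact trapping region $U'\subset U_1$ containing the maximal invariant set of $U_1$, and with an open trapping region $H\supset U_0$. We put $W=\Sigma\cap(U'\setminus H)$ and require:

- the chain recurrent set in $H\cap B$ is hyperbolic, and $h$ is smooth near it;
- $h$ is piecewise smooth near $W$, and for some $\chi>0$ all chains in $W$ satisfy
$$\|A^n\|\ge C^{-1}e^{\chi n}.\tag{2.2}$$

Let $\Lambda$ be the set of points whose whole orbit stays in $W$. Replacing $U'$ by a forward image and $H$ by a backward image, we can take $W$ as close to $\Lambda$ as we wish. The *basin* of $H$ is the set of points whose forward orbit enters $H$.

### 2.3. Products of matrices.

Put $\kappa(M)=|\det M|/\|M\|^2$.

**Lemma 2.2.** *Let $0<a_j\le1$. Suppose that $\|M_{j+1}M_j\|\ge a_j\|M_{j+1}\|\|M_j\|$ and $\kappa(M_j),\kappa(M_{j+1})\le a_j^2/100$ for $1\le j<k$. Then*
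$$\|M_k\cdots M_1\|\ge\prod_j\|M_j\|\prod_j\frac{a_j}2.$$

*Proof.* Write $M_j/\|M_j\|=u_j\otimes\ell_j+E_j$, with $u_j,\ell_j$ of norm one and $\|E_j\|=\kappa(M_j)$. The hypothesis gives $|\ell_{j+1}(u_j)|\ge0.9a_j$. If $|\ell_j(v)|\ge a_{j-1}|v|/2$, then $M_jv$ makes an angle at most $2\kappa(M_j)/a_{j-1}\le a_j/50$ with the line of $u_j$. Hence $|\ell_{j+1}(M_jv)|\ge a_j|M_jv|/2$. Start with the vector most expanded by $M_1$ and use induction. ∎

By (2.1), (2.2) and [BG], the chains of a hyperbolic broken flow form a uniformly hyperbolic cocycle. So there is $a>0$ with
$$\|A'A\|\ge a\|A'\|\|A\|\tag{2.3}$$
for consecutive chains $A,A'$. The unstable direction is determined by the recent past, and the stable direction by the near future, up to exponentially small errors.

**Remark 1.** By Lemma 2.2, inequalities (2.2) and (2.3) hold, with slightly worse constants, for every sequence of matrices whose pieces of some fixed length are close to chains. This covers pseudo-orbits with small errors and small perturbations.

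An *unstable curve* is a Lipschitz curve whose tangent vectors lie in a closed convex cone such that, for some $c>0$, we have $|A^nv|\ge c\|A^n\||v|$ for all $v$ in the cone and all chains starting on the curve. *Stable curves* are defined in the same way with $g^{-1}$.

## 3. Construction of a hyperbolic broken flow.

**Proposition 3.1.** *Let $X$ be generic and let $\varepsilon>0$ be small. There are a smooth field arbitrarily $C^1$ close to $X$ and a piecewise affine jump $h$, arbitrarily $C^0$ small and with $\operatorname{Lip}(h-\mathrm{id})\le C\varepsilon$, that define a hyperbolic broken flow.*

Let $\Delta$ be the maximal invariant set of $B$ minus the basins of all periodic sinks. It is compact and invariant. Denote by $D(I)$ the derivative of the holonomy of $X$ along an orbit segment $I$.

An ergodic measure whose largest normal exponent is negative is carried by a sink. So, for every $L$, the logarithm of the norm of the linear Poincaré flow at time $L$ has non-negative integral for all invariant measures on $\Delta$. Taking $L\gg T$ and using submultiplicativity, we obtain the following. Given $\eta,T>0$, every sufficiently accurate pseudo-orbit of length $n$ near $\Delta$, cut into pieces $I_j$ of length at most $T$, satisfies
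$$\sum_j\log\|D(I_j)\|\ge-\eta n-C(\eta,T).\tag{3.1}$$

Fix a large constant $K$, which will depend only on $\varepsilon$. An orbit arc without self-intersection is *flexible* if it has crossings $x_1,x_2,x_3$ with $\Sigma^0$, in this order, such that
$$\|D(x_2,x_3)\|\,\|D(x_1,x_2)\|>K\|D(x_1,x_3)\|.\tag{3.2}$$

**Lemma 3.2.** *A compact invariant set $Y\subset\Delta$ without flexible arcs is hyperbolic.*

*Proof.* Let $Y'$ be $Y$ minus its isolated periodic orbits. There are finitely many periodic orbits of bounded period, so every orbit arc in $Y'$ is a limit of arcs in $Y$ without self-intersection. Hence (3.2) never holds in $Y'$.

Cut an orbit of $Y'$ into long pieces. By (3.1), and since each cut costs at most a factor $K$, the norm at time $n$ is at least $C^{-1}e^{-bn/4}$. With (2.1) and [BG] this gives a dominated splitting on $Y'$. It extends to $Y$, since all but finitely many of the isolated orbits lie near $Y'$ and the others are saddles. By (R2), every ergodic measure on $Y$ is hyperbolic of saddle type. Therefore $Y$ is hyperbolic. ∎

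*Proof of Proposition 3.1.*

**(a) Where to perturb.** By Lemma 3.2 and compactness there are finitely many small discs $D_i\subset\Sigma^0$, bases of embedded tubes of flexible arcs, such that orbit segments near $\Delta$ which avoid slightly smaller discs are uniformly hyperbolic. Number the tubes by increasing duration. We write $C_*\ge1$ and $\chi_*>0$ for constants that depend on these choices but not on the large time $T$ introduced next.

Move the circles $\partial D_i$ slightly, so that no orbit meets them more than twice in time $10^4T$. This is ordinary general position. One first avoids the periodic orbits of bounded period, and then three incidences impose three independent conditions on a point of a surface.

Call a passage through a tube *selected* if it overlaps in time with no passage of smaller index. Selected passages are disjoint, and every passage is within time $C_*$ of a selected one. Let $V_i\subset D_i$ be the closure of the set of starting points of selected passages.

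Call a passage *doubtful* if it starts in a very thin neighborhood $N$ of $\bigcup\partial V_i$. A passage starting on $\partial V_i$ either starts on $\partial D_i$, or overlaps a shorter passage that starts on some $\partial D_j$. An interval overlaps at most three disjoint longer intervals. So there are at most eight doubtful passages in time $1000T$.

**(b) The jumps.** Tile the plane with very thin small rhombi whose long axes are parallel to a unit vector $e$. On each tile let $\varphi$ be the distance to its boundary. A *layer* is a map given on each tile by
$$x\mapsto x+t\varphi(x)e,\qquad t\in[0,\varepsilon],$$
where $t$ may depend on the tile. Its one-sided derivatives are as close as we wish to $I\pm t\,e\otimes e^\perp$.

A *snake* is a horizontal layer followed by a vertical one. The identity, the two elementary nilpotent matrices and their product span all $2\times2$ matrices. Hence there is $c=c(\varepsilon)>0$ such that, for any fixed signs and any matrices $P,Q$, the derivative $J$ of a snake satisfies
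$$\max_{t_1,t_2}\|QJP\|\ge c\|Q\|\|P\|.\tag{3.3}$$

We put snakes at the three crossings $x_1,x_2,x_3$ of each tube, over a neighborhood of $V_i$ contained in $V_i\cup N$. Along an orbit, choose a maximal family of disjoint passages at which all six layers are present, containing all such passages that are not doubtful. We call these *main* passages. Every other passage that meets a layer is doubtful.

Cut the orbit at the first snake of each main passage. If two successive passages that meet layers are more than $10T$ apart, also divide the gap into pieces of length between $T$ and $2T$, the first and last of length $T$. These cuts are called *main* and *free* respectively, and the resulting pieces are *blocks*. Blocks have length at most $100T$, and those adjacent to a free cut have length at least $T$. Between main passages the unperturbed derivative is hyperbolic, with constants $C_*,\chi_*$.

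**(c) The amplitudes.** Let $M$ be the perturbed derivative along a block, without the snake at its initial cut, and let $D$ be the unperturbed one. We claim that the amplitudes $t$ can be chosen so that, for an absolute constant $\theta>0$ and all choices of signs:

1. $\|M\|\ge\theta\|D\|$ for each block, and likewise for two blocks joined at a free cut;
2. $\|M\|\ge\theta c^2K\|D\|$ if the block starts at a main cut;
3. $\|M'JM\|\ge\theta c\|M'\|\|M\|$ if $M,M'$ are joined at a main cut with snake $J$.

We treat the six layers in six stages, the two at $x_1$ last. Within a stage we treat groups of starting points one after the other. The set $N$ is divided, with bounded multiplicity, into groups none of which is met twice in time $1000T$. All remaining points form one more group. Each group is cut into square patches, much smaller than all patches used before, and the amplitude will be constant on each patch.

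Each product in (1)–(3) is affine in each amplitude. Let $\Phi$ be the maximum of its norm over the amplitudes not yet chosen. The products in (3) are taken into account only in the last two stages. In every stage, each product under consideration contains at most one amplitude coming from a main passage. So it contains at most one amplitude from each group.

As a function of this amplitude, $\Phi$ is a norm of an affine function. Thus $\Phi<\theta_0\max\Phi$ only on a fraction at most $4\theta_0$ of $[0,\varepsilon]$.

Up to negligible errors, the number of functions $\Phi$ that involve a given patch is bounded by an absolute constant. Indeed, the unperturbed derivatives are nearly constant along the orbit of the patch. The relevant products contain boundedly many layers, and boundedly many nearby passages are doubtful. Each earlier amplitude takes boundedly many values near the orbit of the patch.

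So we can choose the amplitude on the patch in such a way that each $\Phi$ decreases by at most an absolute factor. Each product contains boundedly many amplitudes, so its final norm is at least $\theta$ times the initial value of $\Phi$. Now (1) follows by comparing with zero amplitudes, (2) follows from (3.2) and (3.3), and (3) follows from (3.3).

Finally, let $H$ consist of a neighborhood of $U_0$ and trapping neighborhoods of finitely many sinks, so large that the remaining invariant set is very close to $\Delta$. Omit the tiles near these sinks. Take the smooth approximation of $X$ very accurate and the tiles very small and thin. This affects (1)–(3) only by a factor $2$.

**(d) Hyperbolicity.** Layers nearly preserve area. So (2) gives $\kappa(M)\le C(\varepsilon)K^{-2}$ for blocks starting at main cuts. Blocks adjacent to free cuts have $\kappa(M)\le C_*e^{-\chi_*T}$. At a free cut, (1) gives $\|M'M\|\ge C_*^{-1}\|M'\|\|M\|$.

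Hence Lemma 2.2 applies, if $K$ is large in terms of $\varepsilon$ and $T$ is large in terms of $C_*$. For a chain of length $n$ with $p$ main cuts and $q$ free cuts, and with $K$ large, it gives
$$\log\|A^n\|\ge\sum_j\log\|D(I_j)\|+p-C_*q-O(1),$$
where the $I_j$ are the blocks.

The sum is at least $\chi_*n-C_*(p+q)-O(1)$. By (3.1) it is also at least $-\eta n-O(1)$. We average these two bounds with weights $1/C_*$ and $1-1/C_*$, and use $q\le n/T+2$:
$$\log\|A^n\|\ge\Big(\frac{\chi_*}{C_*}-\eta-\frac{C_*+1}{T}\Big)n-O(1).$$
The coefficient is positive for $T$ large and $\eta$ small. ∎

## 4. Folds in general position.

Given $m$, the transversality theorem provides an arbitrarily small smooth perturbation with the following properties in $W$:

- no periodic orbit of period at most $m$ meets $S$;
- an orbit segment of length $m$ meets $S$ at most twice, and only once if it meets a vertex;
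- the double incidences are transverse, hence finite in number.

We now use dissipation to improve on this. The next lemma says that the points with an infinite past in $W$ have transverse dimension less than one.

**Lemma 4.1.** *Assume the above for a large $m$. There is $\beta>0$, depending only on $b$ and the Lipschitz constants of $g^{\pm1}$, with the following property. For small $r$, consider all $r$-pseudo-orbits $(x_j)_{j\le0}$ in $W$ of all maps $\psi\circ g$, with $\psi$ in a fixed $C^1$ neighborhood of the identity. They can be divided into at most $Cr^{\beta-1}$ classes so that two members of a class satisfy*
$$\ell_0(x_0'-x_0)=\sum_{j\le0}\ell_j\big((\psi'-\psi)(gx_{j-1})\big)+O(r).\tag{4.1}$$
*Here $\ell_0$ is a unit covector which nearly annihilates the unstable direction, and $|\ell_j|\le Ce^{-\chi|j|}$.*

*Proof.* Cut $\Sigma$ into squares of very small side $\delta$, and time into blocks of $m$ steps. Record the squares at the ends of the blocks and the cells of smoothness that are visited. From a given square, the number of possible sequences of cells in one block is bounded independently of $m$. Each sequence determines a block derivative $M$ up to a small error, and the image then meets at most $C\|M\|$ squares.

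Let $\sigma_2(M)=|\det M|/\|M\|$, and give a record of $k$ blocks the weight $\prod C\sigma_2(M_i)$. By (2.3), for a suitable $C$ this bounds the smaller singular value of the whole product. By (2.1), the total weight of all records of $k$ blocks is at most
$$C_\delta(C'e^{-bm})^k\le C_\delta e^{-bkm/2}.$$

Read each pseudo-orbit backwards until its weight first falls below $r$, and take this record as its class. Its weight is at least $r/C_m$, and its length is at least a constant times $\log(1/r)$. This gives the count.

The difference of two members of a class solves an inhomogeneous linear recursion whose matrices are covered by Remark 1. Let $\ell_0$ annihilate the major axis of the image of their product, and let $\ell_j$ be its pull-backs, set to zero beyond the record. Summing the recursion gives (4.1). ∎

**Corollary 4.2.** *Every stable curve contains a point whose backward orbit leaves $W$.*

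*Proof.* Take $\psi=\psi'$ in (4.1). The other points of the curve are covered by $Cr^{\beta-1}$ arcs of length $O(r)$. ∎

Let $x\in\Lambda$ be an interior point of an edge of $S$ whose orbit has no other incidence with $S$ within $m$ steps. Let $A_0,A_1$ be the two derivatives at $x$. Let $u$ be a unit unstable vector at $x$, and $\ell$ a unit covector annihilating the stable direction at $g(x)$. The numbers $\ell(A_0u)$ and $\ell(A_1u)$ are bounded away from zero. We call $x$ a *fold* if they have opposite signs.

**Remark 2.** At a fold, the edge is uniformly transverse to both invariant directions. Indeed, $A_1-A_0=w\otimes\nu$, where $\nu$ annihilates the direction $e$ of the edge. The change of sign bounds $|\nu(u)|$ from below. Moreover, for some convex combination $A_t$ the covector $\ell A_t$ annihilates $u$. So $\ell(A_0e)=\ell(A_te)$ is also bounded away from zero.

We say that a hyperbolic broken flow is *$m$-clean* if:

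- near $\Lambda$ the singular set is a finite disjoint union $F$ of segments whose endpoints are not in $\Lambda$;
- all points of $F\cap\Lambda$ are folds;
- no orbit in $\Lambda$ meets $F$ twice within $m$ steps.

We then shrink $W$ so that the transversality and the separation in time hold throughout $W$, for visits to a neighborhood of $F$. We simply say *clean* when $m$ is large compared with the hyperbolicity constants.

**Proposition 4.3.** *A hyperbolic broken flow can be made $m$-clean, for any $m$, by an arbitrarily small smooth perturbation followed by smoothing $h$ along parts of $S$. If it is already clean, no smoothing is needed.*

*Proof.* Take $m$ large and assume general position for orbit segments of length $3m$. Let $z$ be a vertex, or the first point of a double incidence of gap at most $m$.

Let $v$ be a smooth vector field, transverse to the unstable direction at $z$, supported in a neighborhood of $z$ to which no orbit returns within $m$ steps. Put $\psi_t=\mathrm{id}+tv$. This does not change the incidence. If $z$ has infinite pasts of the same class for two parameters $t,t'$, then (4.1) gives
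$$|t-t'|\le Ce^{-\chi m}|t-t'|+Cr.$$
So the parameters for which $z\in\Lambda$ have measure $O(r^\beta)$ for every $r$, hence measure zero. The condition $z\notin\Lambda$ is open, so we can remove the finitely many points $z$ one at a time.

Now $\Lambda\cap S$ is the disjoint union of two compact sets, the folds and the other points. Mollify $h$ in a very thin neighborhood of the second set. This introduces derivatives close to convex combinations $A_t$ of $A_0$ and $A_1$, and there $|\ell(A_tu)|$ is bounded below. Such steps are $m$ apart, so Lemma 2.2 shows that (2.2) persists, with constants independent of large $m$. ∎

We also need a quantitative version.

**Lemma 4.4.** *Let $g$ be clean. There are a smooth family $\psi_t$ with $\psi_0=\mathrm{id}$, and $c_0>0$ depending only on the hyperbolicity, dissipation and Lipschitz constants, with the following property. For each $t_0>0$ and all small $r$, there is $|t|<t_0$ such that no $r$-pseudo-orbit of $\psi_t\circ g$ in $W$ with an infinite past comes within $r$ of $F$ at two distinct times less than $c_0\log(1/r)$ apart.*

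*Proof.* Let $\psi_t=\mathrm{id}+tv$, where $v$ is supported near $F$ and equals a unit tangent vector of $F$ near $F\cap W$. Consider two bad pseudo-orbits, for parameters $t$ and $t'$, both near $F$ at times $0$ and $n$. Suppose that their pasts are in the same class, and that they visit the same small squares and cells between times $0$ and $n$. At a cost $O(r)$ we may assume that they lie on $F$ at both times.

Pull the conormal of $F$ at time $n$ back to covectors $\nu_j$. By Remark 2, $|\nu_j|\le Ce^{-\chi j}|\nu_0|$, and the kernel of $\nu_0$ is transverse to $F$. The field $v$ is not met for $0<|j|<m$. Since the differences at times $0$ and $n$ are parallel to $F$, summing the recursion gives
$$|x_0'-x_0|\le C\big(e^{-\chi m}|t'-t|+r\big).$$
Substituting in (4.1), we get $|t'-t|\le Cr$. Hence the parameters that are bad for some $n\le c_0\log(1/r)$ have measure at most $Cr^{\beta-Cc_0}$. This tends to zero if $c_0$ is small. ∎

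## 5. Attractors that meet every unstable curve.

### 5.1. Growth of unstable curves.

**Lemma 5.1.** *Let $g$ be clean. There are $\delta>0$ and a compact family $\mathcal A$ of unstable curves, of length comparable to $\delta$, such that the following holds for all small smooth perturbations of $g$. Every unstable curve either meets the basin of $H$, or has a subarc which is mapped onto a member of $\mathcal A$ without meeting $F$ on the way.*

*Moreover, once the length exceeds $C\rho$, the iterates can be kept at distance $\rho$ from $F$. In particular, from length $\delta$ on, the procedure can be continued indefinitely outside a fixed neighborhood $V$ of $F$.*

*Proof.* After passing to a subarc and iterating, the tangent vectors lie in a narrow cone around the unstable direction. A curve of length at most $\delta$ comes near $F$ at most once in $m$ steps, and by Remark 2 it crosses $F$ at most once. Remove the part near $F$ and keep the longer remaining piece. This costs a factor at most $3$, while the expansion in $m$ steps is at least $C^{-1}e^{\chi m}$.

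We stop at a time when the last $m/2$ iterates were away from $F$. The resulting curves are Lipschitz graphs tangent to a continuous cone field, and $\mathcal A$ is the closure of this family. ∎

**Remark 3.** The first assertion remains true if the perturbed map is further modified in a small set $Z$ near a point of $F$, provided that for some $K,\tau,T$:

1. in $Z\cap W$ the derivative is close to $A_0$ or to $A_1$, and changes type only across at most $K$ segments nearly parallel to $F$;
2. $Z\subset Z'$, where $\operatorname{diam}Z'\le K\tau$ and $d(Z,\partial Z')\ge\tau/K$;
3. no orbit in $W$ meets $Z'$ twice within $T$ steps, and $T$ is large in terms of $K$.

Indeed, a curve longer than $10K\tau$ can discard the part that meets $Z$. A shorter curve that meets $Z$ is replaced by a subarc of $Z'$ which crosses none of the segments. This costs a factor bounded in terms of $K$, and the curve then has $T$ steps to recover.

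Let $O$ be a periodic saddle whose orbit misses $F$. An unstable curve *reaches* $O$ if one of its iterates crosses $W^s_{\rm loc}(O)$, along an orbit that misses $F$. By the inclination lemma, it then reaches whatever $W^u(O)$ reaches. A finite set $\mathcal O$ of such saddles is *sufficient* if every unstable curve meets the basin of $H$ or reaches a member of $\mathcal O$.

**Lemma 5.2.** *A clean flow has a sufficient set for which the routes starting from curves of $\mathcal A$ avoid $V$. Any sufficient set remains sufficient after small smooth perturbations, and after modifications as in Remark 3 with $\tau$ small.*

*Proof.* Continue the procedure of Lemma 5.1 forever. Unless it ends in $H$, it gives an orbit avoiding $V$, which lies at bounded time intervals well inside an unstable curve of length comparable to $\delta$. This orbit accumulates on the recurrent part of the maximal invariant set of $W\setminus V$, which is a hyperbolic set of a smooth flow. By the closing lemma for hyperbolic sets, finitely many saddles approximate that recurrent part as well as we wish. Their local stable manifolds have uniform size, so one of them is crossed.

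For the second assertion, each curve of $\mathcal A$ meets $H$ or crosses a local stable manifold in finite time. This is an open condition on the curve and on the map. Now use the compactness of $\mathcal A$, with Lemma 5.1 and Remark 3. ∎

### 5.2. Creation of a sink.

**Proposition 5.3.** *A clean hyperbolic broken flow can be modified, with an arbitrarily small $C^0$ change and an arbitrarily small increase of $\operatorname{Lip}(h-\mathrm{id})$, into a clean one, with a larger $H$, in which every unstable curve meets the basin of $H$.*

*Proof.* Fix a sufficient set $\mathcal O$. We reduce the number of its members whose unstable manifold misses the basin of $H$. When there are none left, the proposition holds.

Among these members choose $O$ in a terminal class of the relation "reaches". Then every subarc of $W^u(O)$ reaches $O$.

If the closure of $W^u(O)$ misses $F$, it is a hyperbolic set of a smooth flow which contains its unstable manifolds. So it is an attractor, and we add a trapping neighborhood of it to $H$.

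Otherwise $W^u(O)$ itself crosses $F$. For if it did not, it would consist of smooth unstable arcs of uniform size, and by Remark 2 these cannot approach $F\cap\Lambda$ without crossing $F$. Choose a crossing point $z$ whose backward orbit misses $F$, and a transverse homoclinic point $w$ of $O$ whose orbit misses $F$.

**(a) A periodic fold.** Fix a small $\eta$ and let $\rho$ be very small. Take a subarc of $W^u(O)$ of length $\eta\rho$ starting at $z$. As $z$ is not periodic, this arc grows to length $C\rho$ before it returns near $z$. By Lemmas 5.1 and 5.2, it then reaches one of finitely many saddles while staying outside $B(z,\rho)$. Those of the saddles that can be reached in this way reach $O$ in turn, along finitely many fixed orbits that miss $F$.

So there is a point of the arc whose forward orbit misses $F$ and $B(z,\rho)$ and converges to $O$. By the inclination lemma, we may assume that its last approach to $O$ follows the orbit of $w$.

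For large $n$, a nearby point $z_n$ follows this route, turns $n$ times around $O$, and then follows the past of $z$ until it lands at a point $q\in F$ close to $z$. Insert a smooth jump after $h$, of $C^1$ size $O(\eta)$ and supported in $h(B(z,\rho))$, which is a translation near $h(q)$ and takes $h(q)$ to $h(z_n)$. Now $q$ is periodic. The rest of its orbit stays at a distance from $F$ that is bounded below independently of $n$.

The manifold $W^u(O)$ contains unstable arcs of uniform length which cross $F$ on both sides of $q$, at distances tending to zero as $n\to\infty$. One is the arc through $z$. Another comes from the arc through $w$, after slightly fewer turns around $O$. The new jump affects neither of them.

By an arbitrarily small piecewise smooth change we make the return map $R$ at $q$ affine on each side of $F$ near $q$. Near $q$ we have $g(\xi)=A_*\xi+\mathbf b\,\varphi(x)$. Here $F=\{x=0\}$, $A_*$ is a convex combination of $A_0$ and $A_1$, and
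$$\varphi(x)=\max(t_+x,-t_-x),\qquad t_\pm>0.$$
Take the $x$-axis along the image of $\mathbf b$ after one return. Since $q$ is a fold, we can choose $A_*$ so that it contributes nothing to the upper left entry of $DR$. After rescaling $y$ by a bounded factor and choosing orientations,
$$R(x,y)=\big(L(\varphi(x)+y),\ \gamma x+dy\big),\qquad |\gamma|+|d|\le\sigma/L.$$
By Remark 2, the numbers $t_\pm$ and the distortion of the coordinates are bounded independently of $n$. We have $L\to\infty$ as $n\to\infty$. Also $\sigma\le C|\det DR|\to0$, by (2.1).

The two branches of $R$ have determinants of the same sign and unstable multipliers of opposite signs. So one of them has a positive stable multiplier. The half of its stable curve that lies on its own side of $F$ is therefore invariant. It has uniform length and lies in $\{y<0\}$, close to $y=-\varphi(x)$. One of the two arcs above crosses it. Hence $W^u(O)$ contains a sequence of nearly horizontal arcs, crossing $F$ at negative heights, that converge to the unstable arc through $q$.

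**(b) Opening the fold.** Fix a small $\epsilon$ and a large constant $K_0$, and take $n$ so large that $\sigma K_0\ll\epsilon^3$. Then take $\tau$ very small, and put
$$\varrho=\frac{\tau}{K_0L},\qquad e(y)=\epsilon\max(|y|-\varrho/2,\,0).$$
Let $\zeta(x)$ be a periodic zigzag with values in $[0,\epsilon\varrho/4]$, such that $-\zeta$ has the slopes $t_+$ and $-t_-$. Define
$$p(x,y)=\max\big\{\varphi(x),\ \tau-e(y)-\min(\zeta(x),e(y))\big\},$$
$$Z=\{\varphi\le\tau,\ |y|\le2\tau/\epsilon\},\qquad Z'=\{\varphi\le\tau+\varrho,\ |y|\le3\tau/\epsilon\}.$$
Then $p=\varphi$ outside $Z$. We replace $\varphi$ by $p-\tau\vartheta$, where $\vartheta$ is a smooth cutoff equal to $1$ on $Z'$, supported in the ball of radius $\tau/\epsilon^2$, with gradient $O(\epsilon^2/\tau)$.

All new derivatives are within $C\epsilon$ of the segment $[A_0,A_1]$. Outside the rectangle
$$Q=\{\varphi\le\tau+\varrho,\ |y|\le\varrho\}$$
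they are within $C\epsilon$ of $A_0$ or of $A_1$.

On $Q$ we have $|p-\tau|\le\varrho$, and so
$$R(Q)\subset\{\varphi\le\tau/2,\ |y|\le\varrho/4\}.$$
On this last set $R(x,y)=(Ly,\gamma x+dy)$, whose eigenvalues are small. So $q$ is a sink which attracts $Q$. We add to $H$ a trapping neighborhood that contains $Q$. By Remark 1, the broken flow is still hyperbolic.

To see that $W^u(O)$ meets the new basin, take the first arc of the above sequence whose height has modulus at most $\tau/\epsilon^3$. The modification does not affect its past. Along this arc the function $p-\tau\vartheta+y$ is negative at $x=0$ and positive for $|x|=C\tau/\epsilon^3$. A zero of this function is mapped to $\{x=0,\ |y|\le\varrho/4\}\subset Q$.

**(c) The set $\mathcal O$ remains sufficient.** The first two conditions of Remark 3 hold with $K$ independent of $\tau$, because the construction is invariant under scaling. For the third, let
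$$E=\{|y|\le\varrho/4\}\cup\{\varphi\ge4\tau,\ |y|\le\varphi/4\}.$$
The formula for $R$ shows that $R(Z')\subset E$. It also shows that $E$ is forward invariant as long as the orbit stays in the affine neighborhood of $q$. Moreover $E\cap Z'\subset Q$.

So an orbit in $W$ must leave that neighborhood between two visits to $Z'$. This takes a time that tends to infinity as $\tau\to0$. All these properties survive a sufficiently small application of Proposition 4.3, which makes the flow clean again. By Lemma 5.2, $\mathcal O$ is still sufficient, and the number we are reducing has dropped. ∎

## 6. Removing the folds.

We now have a clean flow in which every unstable curve meets the basin of $H$, and every stable curve has a point that leaves $W$ in the past. We show that on $F$ both kinds of escape occur on fairly large intervals, and survive perturbation.

**Lemma 6.1.** *Let $\theta>0$, and suppose that such a flow is $m$-clean with $m$ large in terms of $\theta$. For small $s$, every subarc of $F$ of length $s$ contains a point $x$ such that every sequence with*
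$$|y_0-x|\le s^{1+\theta},\qquad |y_{j+1}-g(y_j)|\le s^{1+\theta}e^{\chi j}$$
*enters $H$. The same holds for $g^{-1}$, with exit from $U'$. Both statements are uniform under small smooth perturbations.*

*Proof.* Fix $\theta'\ll\theta$. Take $m$ large and then $\delta$ small. Along two sequences that stay $\delta$-close, the derivatives, including mean value matrices across $F$, are close except at one step in $m$. By (2.3), the norms of their products over $k$ steps differ by a factor at most $Ce^{\theta'k}$.

The arc is unstable, by Remark 2. Apply the procedure of Lemma 5.1. It reaches $H$ or length $\delta$ after $n\le C\log(1/s)+O(1)$ steps, and loses a factor at most $3^{n/m+1}$. By compactness of $\mathcal A$, some point $x$ of the arc then enters $H$ in bounded further time, with a definite margin.

Let $D_j$ be the norm of the derivative of $g^j$ at $x$. The length estimate gives $D_j\le Cs^{-1}e^{2\theta'n}$ for $j\le n$. By induction on $j$, using (2.2) and (2.3),
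$$|y_j-g^jx|\le Ce^{\theta'n}\sum_{i\le j}s^{1+\theta}e^{\chi i}\frac{D_j}{D_i}\le Cn\,s^\theta e^{3\theta'n}.$$
This tends to zero with $s$, so $(y_j)$ also enters $H$. For $g^{-1}$ the argument is the same, with Corollary 4.2 in place of Proposition 5.3. ∎

*Proof of Theorem 2.1.* Apply Propositions 3.1, 4.3 and 5.3. Let $\epsilon$ be so small that Remark 1 covers perturbations of Lipschitz size $C\epsilon$. Let $e^{C_1}$ bound the Lipschitz constants of $g^{\pm1}$.

**(a) Constants.** For a small scale $s$ put
$$N=\lfloor c\log(1/s)\rfloor,\qquad N_1=C_2N,\qquad\text{where }\chi(C_2-2)>C_1+2.$$
Choose $c$ so small that $e^{C_1N_1}\le s^{-1/8}$ and $N_1<c_0\log(s^{-1/4})$. Then choose $\theta\ll\epsilon c$.

Make the flow $m$-clean as required by Lemma 6.1. By Lemma 5.2, with $\mathcal O$ empty, this preserves the conclusion of Proposition 5.3. Finally take $s$ small and apply Lemma 4.4 with $r=s^{1/4}$. We still call the resulting map $g$.

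**(b) Intervals.** Lemma 6.1 provides intervals of radius $s^{1+\theta}$ in $F$, which we call *forward gaps* and *backward gaps*. Cut $F$ at the centres of suitable forward gaps, into intervals $I$ of length at most $10s$, each with a backward gap well inside it.

Call $I$ *active* if it contains a point of a bi-infinite $s^{1/2}$-pseudo-orbit in $W$. Lemma 4.4 and the choice of $c$ give
$$d(g^jI,F)\ge s^{1/4}/2\qquad\text{for active }I\text{ and }0<|j|\le N_1.\tag{6.1}$$

For each active $I$, let $\phi_I$ be a piecewise linear homeomorphism of $I$ fixing its endpoints. We choose it to stretch the backward gap over all of $I$ except two end intervals contained in the forward gaps. Its slopes lie between $s^\theta/C$ and $Cs^{-\theta}$.

**(c) The perturbation.** There are at least $N/C$ times $k\in[1,N]$ at which $g^{-k}I$ lies well inside $\Sigma^1$. Since $\theta\ll\epsilon c$, we can write $\phi_I$ as a composition of that many homeomorphisms with slopes in $[e^{-\epsilon},e^\epsilon]$. For this, interpolate through the maps whose derivatives are proportional to $(\phi_I')^t$, $0\le t\le1$.

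Carry these factors, in order, to the curves $g^{-k}I$. The curves are smooth by (6.1), and they are almost straight and almost affinely parametrized. Extend each factor to a rhombus having the curve as a diagonal, as the identity on its boundary. This gives jumps of Lipschitz size $C\epsilon$ and of $C^0$ size at most $Cse^{C_1N}<s^{1/2}$.

The $k$-th image of such a rhombus lies within $Cs^{3/4}$ of $F$. So (6.1) has two consequences:

- the rhombi have disjoint interiors;
- the forward iterates of an active interval, and its backward iterates beyond time $N$, meet no rhombus up to time $N_1-N$.

Let $g'$ be the map obtained by inserting all these jumps.

**(d) The folds are wandering.** Suppose that $x\in F$ has its whole $g'$-orbit in $W$. This orbit is an $s^{1/2}$-pseudo-orbit of $g$, so $x$ lies in an active interval $I$.

Suppose first that $x$ is in a forward gap. Its forward orbit has no errors, as a pseudo-orbit of $g$, before time $N_1-N$. At later times $j$ the errors are at most $Cse^{C_1N}\le s^{1+\theta}e^{\chi j}$, by the choice of $C_2$. By Lemma 6.1 the orbit enters $H$, a contradiction.

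Otherwise $\phi_I^{-1}(x)$ is in the backward gap. After time $N$, the backward $g'$-orbit of $x$ continues the backward $g$-orbit of $\phi_I^{-1}(x)$. The same estimate shows that it leaves $W$, again a contradiction.

So the maximal invariant set of $g'$ in $W$ misses $F$. Near it, the derivatives of $g'$ are $C\epsilon$-close to those of the smooth part of $g$. Mollify the total jump at a very small scale. The trapping regions persist, and by Remark 1 the maximal invariant set between them is hyperbolic. So is the chain recurrent set in $H\cap B$. The resulting smooth field is $O(\varepsilon)$-close to $X$ in the $C^1$ topology, with $\varepsilon$ as in Proposition 3.1. ∎

## 7. Extension to equilibria and construction of the set $\mathcal D$.

**Theorem 7.1.** *For a residual set of $X\in\mathfrak X_-(U)$, the chain class of each equilibrium is either the equilibrium itself or a Lorenz attractor.*

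*Proof.* Let $\mathcal C$ be a non-trivial class containing an equilibrium $o$. If $\dim W^s(o)=1$, then (R3) makes $\mathcal C$ Lyapunov stable for $-X$. This is impossible, since $-X$ expands volume. Hence all equilibria in $\mathcal C$ have one dimensional unstable manifolds. By (R3), $\mathcal C$ is Lyapunov stable, and a separatrix $\Gamma$ of $o$ is dense in it.

Say that $\Gamma$ is *captured* if it enters a trapping region that does not contain $o$. This is an open condition, and $X$ does not satisfy it. We may assume that $X$ lies on the boundary of none of the countably many open sets defined in this way. Then no small perturbation of $X$ captures $\Gamma$.

By Hayashi's connecting lemma [Ha], arbitrarily small perturbations turn $\Gamma$ into a homoclinic loop which contains any prescribed initial arc of $\Gamma$. After further small perturbations the field is smooth, it is linear near $o$, and the transition map along the loop is linear.

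Let $\lambda_u>0$ be the unstable eigenvalue, and let $-\alpha\lambda_u$ be the largest real part of a stable eigenvalue. We may assume that $\alpha$ is irrational. On an entry section we use coordinates $(x,y)$ in which $W^s_{\rm loc}(o)=\{x=0\}$, the loop arrives at the origin, and the half $x>0$ leaves along $\Gamma$. A perturbation of $C^1$ size $O(\epsilon)$, supported within $\mu/\epsilon$ of the origin, makes $\Gamma$ arrive at $(\mu,0)$. For small $\mu$ we can also translate by $\mu$ on a fixed neighborhood.

**Case 1: $\alpha>1$.** The return map has size $O(x^\alpha)$. After translation by a small $\mu>0$, the rectangle
$$Q_\mu=\{|x-\mu|\le\mu/2,\ |y|\le C\mu^\alpha\}$$
is mapped into its interior. It contains the arrival point, so $\Gamma$ is captured. Hence this case does not occur.

**Case 2: $\alpha<1$, with non-real stable eigenvalues.** Negative divergence gives $\alpha>1/2$. The return map is
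$$(x,y)\mapsto G\big((1+y)x^\alpha e^{i\omega\log x}\big),$$
with $G$ real linear. Its first coordinate is $a(1+y)x^\alpha\cos(\omega\log x+\phi)$, which vanishes at the heights $z_k=z_0e^{-\pi k/\omega}$.

For large $k$, the map expands $x$ by about $z_k^{\alpha-1}$ near height $z_k$, and multiplies area by about $z_k^{2\alpha-1}$. So there is a dissipative saddle $P_k$ there, with $|y|\asymp z_k^\alpha$. Its local stable curve crosses the section at height $z_k(1+o(1))$. Its unstable curve runs from $x=0$ to a height of order $z_k^\alpha$. Hence $W^u(P_k)$ crosses $W^s(P_l)$ for all $l\ge k-1$, at points where $x\ll|y|$.

The next image of $W^u(P_k)$ contains an arch whose top has height $(c+o(1))z_k^\alpha$, with $c>0$ depending only on the parity of $k$. Since $\alpha$ is irrational, for suitable large $k$ and $j$ the ratio of this height to $z_j$ is as close to $1$ as we wish. A $C^1$ small perturbation near the top of the arch makes it tangent to $W^s(P_j)$. There $|y|\le Cx$, so the loop, the saddles and the crossings above are unaffected.

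A further small perturbation gives a homoclinic tangency of $P_k$. Its unfolding produces a sink whose basin meets $W^u(P_k)$. Indeed, after flattening the tangency and linearizing, the return map with $n$ turns around $P_k$ has the form
$$(\xi,\eta)\mapsto\big(b_1\lambda_+^n\eta,\ \lambda_-^n(b_2+b_3\xi+b_4\eta)\big),\qquad|\lambda_+\lambda_-|<1,$$
for a suitable value of the unfolding parameter, where $W^u(P_k)=\{\eta=0\}$. It maps a rectangle $\{|\xi|\le\xi_0,\ |\eta|\le C|\lambda_-|^n\}$ into its interior.

Apply the inclination lemma along $P_l\to P_{l-1}\to\dots\to P_k$. For arbitrarily large $l$, it gives a point $(\mu,0)$ of this basin with $\mu\approx z_l$, whose later returns stay at distance at least $c\mu^\alpha$ from the origin. As $\mu^\alpha\gg\mu/\epsilon$, we can send $\Gamma$ to this point without altering its future. So $\Gamma$ is captured, and this case does not occur either.

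**Case 3: $\alpha<1$, with real stable eigenvalues $-\alpha\lambda_u>-\alpha'\lambda_u$.** Negative divergence gives $\alpha+\alpha'>1$. By small perturbations near $o$ we may assume that the loop enters along the weak stable axis. After translation by $\mu$, the return map is
$$(x,y)\mapsto\big(\mu+a_1x^\alpha+a_2yx^{\alpha'},\ a_3x^\alpha+a_4yx^{\alpha'}\big).$$
If $a_1=0$, it maps $Q_\mu$ into its interior, since $\mu^{\alpha+\alpha'}=o(\mu)$. So no small perturbation can achieve $a_1=0$.

The normal bundle of the loop carries two invariant line fields. The first, $E$, is tangent to $W^s(o)$. The second, $E'$, leaves $o$ in the weak stable direction. The condition $a_1=0$ means $E=E'$.

We use a standard lemma of Mañé, in the form given in [Bo]. For every $\epsilon$ there is $T$ with the following property: if, along an orbit arc of duration $T$, the line $E'$ is expanded less than twice as much as $E$, then an $\epsilon$-perturbation of the cocycle along the arc takes $E'$ to $E$. By Franks' lemma for flows [BGV], this perturbation is realized by a $C^1$ small perturbation of the field which preserves the loop.

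It follows that $E\oplus E'$ is dominated along all our loops, with a uniform $T$. These loops contain arbitrarily long initial arcs of the dense orbit $\Gamma$. In the limit, the linear Poincaré flow on $\mathcal C$ has a dominated splitting.

By (R2), $\mathcal C$ is singular hyperbolic. This holds for $X$ rather than $-X$, because its equilibria have one dimensional unstable manifolds. By (R4), $\mathcal C$ is a Lorenz attractor. ∎

**Theorem 7.2.** *There is an open and dense set $\mathcal D\subset\mathfrak X_-(U)$ on which the chain recurrent set is a finite disjoint union of hyperbolic equilibria, hyperbolic basic sets and Lorenz attractors.*

*Proof.* Let $\mathcal D$ be the interior of the set of fields with this property. Let $X$ be generic and satisfy Theorem 7.1. Each of its finitely many chain classes that contain equilibria is isolated in the chain recurrent set.

A complete Lyapunov function gives a finite filtration of $U$ by trapping regions, in which each of these classes is alone in its level. The other levels contain no equilibria. The filtration persists under perturbation. By (R1) and (R4), so does the description of the levels that contain equilibria.

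Apply Theorem 2.1 to the other levels one at a time. Hyperbolicity of the chain recurrent set in a level is an open condition, so we can return to a generic field after each step. At the end, Smale's spectral decomposition shows that we have reached $\mathcal D$. ∎

*Proof of the Corollary.* For a $C^2$ field, the stable set of a hyperbolic basic set that is not an attractor has measure zero [BR]. Each hyperbolic attractor [BR] and each Lorenz attractor [APPV] carries a physical measure that describes almost every point of its basin. This proves the first assertion.

For the second, equilibria have zero asymptotic cycle, and each basic set is coded by a finite graph. As in [Fr] and [Pa], a long path in the graph decomposes into simple loops and a bounded remainder. So the rotation cone is spanned by the closed orbits of the finitely many simple loops. By $\Omega$-stability, nearby fields have the same graphs and the same homology classes. ∎

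Negative divergence was essential in Theorem 7.1, through the inequalities $2\alpha>1$ and $\alpha+\alpha'>1$. We end with the case that our argument leaves open.

**Question.** Let $o$ be an equilibrium of a $C^1$ generic three dimensional flow, with a one dimensional unstable manifold and positive divergence. If its chain class is non-trivial, must it be singular hyperbolic?
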